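\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\wA}{\widetilde{A}}
\newcommand{\wW}{\widetilde{W}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\oQ}{\overline{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
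\numberwithin{equation}{section}

\title[Independence of $\ell$ of monodromy groups]{Subgroups with the class statistics of a Weyl group\\ and independence of $\ell$ of monodromy groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The algebraic monodromy groups of the $\ell$-adic cohomology of a smooth projective variety over a number field are expected not to depend on $\ell$. We show that, after semisimplification, their identity components are conjugate to a single subgroup of $\GL_n(\C)$ for all $\ell$ in a set of Dirichlet density $1$. The same holds for any compatible system whose Frobenius eigenvalues have moderate height, with no assumption on the groups that occur.

The proof rests on a rigidity property of Weyl groups extended by their coroots modulo $2$: the distribution of conjugacy classes in a coset determines the root datum. The analytic input is the zero-free half-plane for Dedekind zeta functions obtained in recent preprints. The generalized Riemann hypothesis would serve as well.
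\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a number field, $\mathcal X$ a smooth projective variety over $K$ and $i\geq 0$ an integer. For each prime $\ell$, let $G_\ell\subset \GL_n$ be the Zariski closure of the image of $\Gal_K$ acting on the semisimplification of ${\rm H}^i(\mathcal X_{\overline K},\Q_\ell)$, and let $G_\ell^\circ$ be its identity component. Over any field of characteristic $0$, a connected reductive subgroup of $\GL_n$ determines, through its root datum and its weights, a conjugacy class of subgroups of $\GL_n(\C)$. We call this class its {\it complex type}.

\begin{thmintro}\label{thmA}
The complex type of $G_\ell^\circ$ is the same for all $\ell$ in a set of primes of Dirichlet density $1$.
\end{thmintro}

The conjectural theory of motives predicts that no prime needs to be omitted \cite{Se94}. Theorem \ref{thmA} is a special case of a statement which does not mention varieties. Let $E$ be a number field. By a {\it compatible system} we mean a family of continuous semisimple representations $\rho_\lambda:\Gal_K\to\GL_n(E_\lambda)$, indexed by the finite places $\lambda$ of $E$, with the following property. There are a finite set $S$ of finite places of $K$ and polynomials $P_v\in E[t]$, for $v\notin S$, such that $\rho_\lambda$ is unramified at $v$ and $\rho_\lambda(\Frob_v)$ has characteristic polynomial $P_v$ whenever $v$ and $\lambda$ have distinct residue characteristics. The system has {\it moderate height} if the logarithmic Weil heights of the roots of $P_v$ are $O(\log q_v)$, where $q_v$ is the norm of $v$. We denote by $G_\lambda$ the Zariski closure of the image of $\rho_\lambda$.

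\begin{thmintro}\label{thmB}
Let $(\rho_\lambda)$ be a compatible system of moderate height. There exist a connected reductive subgroup $G\subset\GL_n(\C)$ and a set $\cL$ of primes of Dirichlet density $1$ such that $G_\lambda^\circ$ has complex type $G$ for every $\ell\in\cL$ and every $\lambda\,|\,\ell$.
\end{thmintro}

One ingredient of the proof is very recent, namely the following assertion.
\begin{itemize}
\item[(Z)] {\it There is $\theta_0<1$ such that no Dedekind zeta function vanishes in the half-plane ${\rm Re}\,s>\theta_0$.}
\end{itemize}
Following the work \cite{OAI} on $\Q(\sqrt{-3})$, it has been obtained by Cureton and Thorner \cite[Thm.~1.1]{CT}, with $\theta_0=31/32$; see also Liu \cite{Liu}. These references are preprints and we use them as a black box. A reader who prefers not to rely on them may read Theorems \ref{thmA} and \ref{thmB} as consequences of (Z), hence of the generalized Riemann hypothesis. To our knowledge they were not known under that hypothesis either.

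Let us recall what was known. Serre \cite{Se81a} proved that the component group and the formal character of $G_\lambda$ do not depend on $\lambda$, and Hui \cite{Hui13} did the same for the formal character of the derived group. These invariants do not distinguish ${\rm G}_2$ from ${\rm SL}_3$ in $\GL_7$, nor ${\rm SO}_{2r+1}$ from ${\rm Sp}_{2r}$ in $\GL_{2r+1}$. Larsen and Pink \cite{LP92} introduced the study of the splitting fields of the $P_v$, on which this paper builds. They showed that, on a set of primes of density $1$, invariants such as the Weyl group depend only on the Frobenius class of $\ell$ in some number field. They obtained more under irreducibility assumptions, and they showed that independence can fail for compatible systems of abstract profinite groups. Later results concern abelian varieties \cite{Pink,Zy}, groups of type ${\bf A}$ \cite{Hui18,HY}, or automorphic systems, as in Dai's treatment of ${\rm G}_2$ \cite{Dai}. The general problem is Question Q3(i) of Hui and Yu \cite{HY}, who describe it as largely open. Over function fields, the corresponding statement is a theorem of Chin \cite{Chin}, which rests on the Langlands correspondence.

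Compatibility only compares the representations one element at a time. So we have to pass from information on individual conjugacy classes to the conjugacy of groups. Our method comes from Chenevier's proof \cite[Thm.~A]{Che} that a subgroup of ${\rm Spin}(7)$ lies in a conjugate of ${\rm G}_2$ as soon as each of its elements does. He turns the hypothesis into an identity between characters, deduces that a well-chosen representation has a fixed vector, and reads off the subgroup from this vector. We apply these three steps to Weyl groups, the vector being the product of the positive roots.

To state the result, let $X$ be a lattice, $Y$ its dual, $A\subset\GL(X)$ a finite group, and $V_1$ an $A$-stable subspace of $V=X\otimes\Q$. A reduced root datum $R$ on $(X,Y)$ is {\it admissible} if its Weyl group $W_R$ lies in $A$ and its roots span $V_1$. We set
$$\oY=Y/2Y,\qquad \wA=\oY\rtimes A,\qquad \wW_R=\oQ_R\rtimes W_R\ \subset\ \wA,$$
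where $\oQ_R$ is the image in $\oY$ of the coroot lattice. For nonempty subsets $B,B'$ of $\wA$, we write $B\approx B'$ if each class function on $\wA$ has the same mean on $B$ as on $B'$.

\begin{thmintro}\label{thmC}
Let $\Delta\subset\wA$ be a subgroup such that $\Delta\approx\wW_{R_0}$ for some admissible $R_0$. There is an admissible root datum $R$, stable under the normalizer of $\Delta$, with the following property. If $R'$ is admissible, $\sigma\in A$ preserves $R'$, $d\in\wA$ normalizes $\Delta$, and
$$\wW_{R'}\,\sigma\ \approx\ \Delta\, d,$$
then $R'$ is conjugate to $R$ under $A$.
\end{thmintro}

The extension by $\oY$ is needed to separate ${\rm SO}_{2r+1}$ from ${\rm Sp}_{2r}$. It is also needed to recover the Weyl group itself, because of a coincidence in type ${\bf F}_4$ (Remark \ref{remF4}).

Here is how Theorem \ref{thmB} is deduced. The square roots of the roots of $P_v$ define a homomorphism $\varphi_v:\Gal_\Q\to\wA$, where $A$ is the symmetry group of the formal character. We consider the class of $\varphi_v(\Frob_\ell)$ as a function of both $v$ and $\ell$. Fix $\ell$ and let $v$ vary, subject to a quadratic residue condition suggested by class field theory. Then this class is distributed like a random element of a coset $\wW_{R_\ell}\sigma_\ell$, where $R_\ell$ is the root datum at $\ell$. Fix instead $v$ and let $\ell$ vary. Then it is distributed according to the Galois group of $\varphi_v$. Assertion (Z) provides a range, $q_v\leq x$ and $\ell\leq x^\eta$, in which both distributions are attained simultaneously. Comparing them, we find a single place $v$ whose Galois group has the statistics of $\wW_{R_\ell}\sigma_\ell$ for a set of $\ell$ of density $1$, and Theorem \ref{thmC} applies.

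We do not treat the remaining primes, the way the component group is glued to $G_\lambda^\circ$, or the field of definition of $G$.

\medskip
{\bf Questions:} {\it Is the conjugacy class of the full group $G_\lambda$ constant on a set of density $1$? Do the $G_\lambda^\circ$ have a common model over $E$ on such a set?}

\medskip
{\sc Applications to Tate classes and to irreducibility}
\smallskip

A subspace is stable (resp.\ fixed pointwise) under some open subgroup of $\Gal_K$ if, and only if, it is so under $G_\lambda^\circ$. Theorem \ref{thmB} has therefore the following immediate consequences.

\begin{corintro}
{\rm (i)} Let $\mathcal X$ be a smooth projective variety over $K$. In the semisimplification of ${\rm H}^{2j}(\mathcal X_{\overline K},\Q_\ell(j))$, the space of vectors fixed by an open subgroup of $\Gal_K$ has the same dimension for all $\ell$ in a set of Dirichlet density $1$.

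{\rm (ii)} Let $(\rho_\lambda)$ be a compatible system of moderate height. Assume that, for each $\ell$ in a set of positive upper Dirichlet density, some $\rho_\lambda$ with $\lambda\,|\,\ell$ is absolutely irreducible on every open subgroup. Then all the $\rho_\lambda$ with $\lambda\,|\,\ell$ have this property, for $\ell$ in a set of Dirichlet density $1$.
\end{corintro}

\tableofcontents

\section{Preliminaries on reflection groups and root data}

\subsection{Degrees}
A {\it reflection group} is a finite group of automorphisms of a finite dimensional $\Q$-vector space $V$ which is generated by reflections. If $W$ is such a group, ${\rm N}(W)$ denotes its number of reflections. The degrees $d_i$ of $W$ satisfy $\prod d_i=|W|$ and $\sum d_i={\rm N}(W)+\dim V$.

\begin{lemma}\label{lemdeg}
Let $W\subset\GL(V)$ be a reflection group.
\begin{itemize}
\item[(i)] If the characteristic polynomials of a finite group $\Delta\subset\GL(V)$ have the same distribution as those of $W$, then $\Delta$ is a reflection group.
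\item[(ii)] If $\sigma\in\GL(V)$ has finite order and normalizes $W$, the distribution of characteristic polynomials in $W\sigma$ determines ${\rm N}(W)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Counting the identity and then the reflections, we see that $\Delta$ has order $|W|$ and contains ${\rm N}(W)$ reflections. Let $\Delta'$ be the subgroup they generate, and $d_i'$ its degrees. For $w\in W$, the quotient $\prod(1-t^{d_i})/\det(1-tw)$ is a polynomial, being the graded trace of $w$ on the coinvariant algebra. The same is thus true for $w\in\Delta'$. Averaging over $\Delta'$, Molien's formula shows that $\prod(1-t^{d_i})/\prod(1-t^{d'_i})$ is a polynomial. It has degree $0$ and constant term $1$. Its value at $t=1$ gives $|\Delta'|=|W|$, so $\Delta'=\Delta$.

(ii) The mean of $1/\det(1-tg)$ on $W\sigma$ is the graded trace of $\sigma$ on $(\Sym\, V)^W$. It equals $1/\prod(1-\varepsilon_it^{d_i})$ for some roots of unity $\varepsilon_i$, a rational function of degree $-\sum d_i$.
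\end{proof}

\subsection{Products of roots}\label{parmac}
For a reflection group $W$, let $J_W\in\Sym^{{\rm N}(W)}V$ be the product of one $(-1)$-eigenvector for each reflection. It is well defined up to a scalar, and it divides every anti-invariant of $W$. So it spans the anti-invariants of degree ${\rm N}(W)$.

If $W$ is contained in a reflection group $W_1$, let $j(W)$ be the span of the $W_1$-orbit of $J_W$. This is Macdonald's representation \cite{Mac}. It is irreducible: an equivariant projection onto a submodule sends $J_W$ to a multiple of itself, hence is a scalar.

We use the classification of reflection subgroups of maximal rank in irreducible Weyl groups, for which we refer to \cite{DPR}. In type ${\bf A}$ there is no proper one. In type ${\bf B}_r$ or ${\bf D}_r$, such a subgroup is given by a partition of the $r$ coordinates into {\it blocks}; it is the product of one group ${\bf B}_s$ ($s\geq 1$) or ${\bf D}_s$ ($s\geq 2$) for each block of size $s$. The exceptional types are recalled in the next proof.

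\begin{lemma}\label{lemmac}
Let $W$ and $W'$ be reflection subgroups of maximal rank of a reflection group $W_1$, with $J_W\in j(W')$. Assume that no irreducible factor of $W_1$ of type ${\bf F}_4$ contains exactly ten reflections of $W'$. Then $W$ and $W'$ are conjugate in $W_1$.
\end{lemma}

\begin{proof}
By irreducibility we have $j(W)=j(W')$. These spaces are tensor products over the irreducible factors of $W_1$, so we may assume that $W_1$ is irreducible. Comparing degrees gives ${\rm N}(W)={\rm N}(W')$.

{\it Types ${\bf B}$ and ${\bf D}$.} A block contributes to $J_W$ the factor $\prod_{p<q}(x_p^2-x_q^2)$, multiplied by $\prod_p x_p$ if it has type ${\bf B}$. So all monomials occurring in $j(W)$ have the same multiset of exponents. It is the union of $\{1,3,\dots,2s-1\}$ for each block ${\bf B}_s$ and of $\{0,2,\dots,2s-2\}$ for each block ${\bf D}_s$. This multiset determines the sizes and types of the blocks, hence $W$ up to a permutation of the coordinates.

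{\it Type ${\bf E}$.} The conjugacy classes have distinct values of ${\rm N}$, as the following lists show.
\begin{itemize}
\item[${\bf E}_6$:] $E_6$ (36), $A_5A_1$ (16), $A_2^3$ (9).
\item[${\bf E}_7$:] $E_7$ (63), $D_6A_1$ (31), $A_7$ (28), $A_5A_2$ (18), $D_4A_1^3$ (15), $A_3^2A_1$ (13), $A_1^7$ (7).
\item[${\bf E}_8$:] $E_8$ (120), $E_7A_1$ (64), $D_8$ (56), $E_6A_2$ (39), $A_8$ (36), $D_6A_1^2$ (32), $A_7A_1$ (29), $D_5A_3$ (26), $D_4^2$ (24), $A_4^2$ (20), $A_5A_2A_1$ (19), $D_4A_1^4$ (16), $A_3^2A_1^2$ (14), $A_2^4$ (12), $A_1^8$ (8).
\end{itemize}

{\it Type ${\bf G}_2$.} The four classes have ${\rm N}=6,3,3,2$. When ${\rm N}=3$ the space $j(W)$ is a line, which determines $W$.

{\it Type ${\bf F}_4$.} There are sixteen classes. They are distinguished by the numbers $({\rm N}_l,{\rm N}_s)$ of reflections in long and in short roots. Up to exchanging the two entries, these pairs are
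$$(12,12),\ (12,4),\ (12,0),\ (6,4),\ (4,4),\ (6,1),\ (4,2),\ (3,3),\ (4,0),\ (2,2).$$
The long roots $\pm x_p\pm x_q$ contain sixteen subsystems of type ${\bf A}_2$. Each consists of all the roots in its plane, and each long root lies in four of them. Let $o_l$ be the least number of reflections that $W$ shares with one of these subsystems. This is the least order of vanishing of $J_W$ along the sixteen corresponding fixed planes, so it only depends on $j(W)$.

We have $o_l=0$ if ${\rm N}_l\leq 3$, and $o_l=3$ if ${\rm N}_l=12$. If ${\rm N}_l$ is $4$ or $6$, the long roots of $W$ are conjugate to $\{\pm x_1\pm x_2,\pm x_3\pm x_4\}$ or to $\{\pm x_p\pm x_q : p<q\leq 3\}$. Each subsystem ${\bf A}_2$ involves three coordinates, so it meets these sets, and $o_l=1$. Define $o_s$ in the same way with short roots. The triple $({\rm N},o_l,o_s)$ separates all the classes except $(6,4)$ and $(4,6)$, which we have excluded.
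\end{proof}

\subsection{Admissible root data}
Let $X,Y,A,V_1$ be as in the introduction, and fix an $A$-invariant scalar product on $V$. An {\it $A$-reflection} is a reflection in $A$ whose $(-1)$-eigenline lies in $V_1$. Let $W_A$ be the group generated by the $A$-reflections. Each of them can be written
$$s(x)=x-\langle x,b_s\rangle a_s,\qquad a_s\in X \text{ primitive},\quad b_s\in Y,\quad \langle a_s,b_s\rangle=2,$$
and we have $(1-s)Y=\Z b_s$. We say that $s$ is {\it split} if $b_s\in 2Y$. If $s\in W_R$, the corresponding root and coroot of $R$ are either $\pm(a_s,b_s)$ or $\pm(2a_s,b_s/2)$. The second case requires $s$ to be split, and we then say that $s$ is {\it symplectic for $R$}.

Let $s_1,\dots,s_k$ be the split $A$-reflections, and set $e_i=a_{s_i}$ and $e_i^\vee=b_{s_i}/2$. For $i\neq j$ the integer $\langle a_{s_i},b_{s_j}\rangle\langle a_{s_j},b_{s_i}\rangle$ lies in $\{0,1,2,3\}$ and is divisible by $4$. So the $e_i$ are orthogonal, $\langle e_i,e_j^\vee\rangle=\delta_{ij}$, and $A$ permutes the $\pm e_i$. An irreducible factor of $W_A$ containing some $s_i$ therefore acts by signed permutations. It is of type ${\bf B}_r$, $r\geq 1$, and some of the $e_i$ are its coordinates.

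An admissible $R$ thus cuts $\{1,\dots,k\}$ into blocks, as in \S\ref{parmac}. Set
$$I_R=\{i : s_i\in W_R \text{ and $s_i$ is symplectic for } R\}.$$
This is a union of blocks, and $R$ is determined by $W_R$ and $I_R$. The coroots of $R$ are of four kinds:
\begin{itemize}
\item[--] the $\pm e_i^\vee\pm e_j^\vee$, with $i\neq j$ in the same block,
\item[--] the $\pm e_i^\vee$, with $i\in I_R$,
\item[--] some of the $\pm 2e_i^\vee$,
\item[--] coroots which vanish on all the $e_i$.
\end{itemize}

If a factor ${\bf F}_4$ of $W_A$ contains exactly ten reflections of $W_R$, they generate a group of type ${\bf B}_3\times{\bf A}_1$. In this case choose a root $\beta$ of $R$ in the factor ${\bf A}_1$. Summing over these factors ${\bf F}_4$, we define
$$\chi_R=\sum_{i\notin I_R}e_i+\sum_\beta\beta\ \in\ X/2X.$$
We have $\chi_{aR}=a\chi_R$ for all $a\in A$.

Let $\Q[X/2X]$ be the representation of $\wA$ with basis $[\psi]$, $\psi\in X/2X$, in which $A$ permutes the basis and $y\in\oY$ multiplies $[\psi]$ by $(-1)^{\langle\psi,y\rangle}$. Let $U$ be the subrepresentation spanned by the $[e_i]$.

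\begin{lemma}\label{lemchi}
Let $R$ be admissible.
\begin{itemize}
\item[(i)] The form $\chi_R$ vanishes on $\oQ_R$. The conditions $i\in I_R$, $e_i^\vee\in\oQ_R$ and $\langle\chi_R,e_i^\vee\rangle=0$ are equivalent.
\item[(ii)] The group generated by the $A$-reflections fixing $\chi_R$ contains $W_R$. It has no factor ${\bf F}_4$ containing exactly ten reflections of $W_R$.
\item[(iii)] The group $\wW_R$ acts on $U$ as a reflection group with $|I_R|+\sum_B|B|(|B|-1)$ reflections, the sum being over the blocks.
\end{itemize}
\end{lemma}

\begin{proof}
The list of coroots shows that $\sum_{i\notin I_R}e_i$ is even on each of them. Each $\beta$ takes only the values $0,\pm2$ on coroots, and vanishes on the $e_i^\vee$. This gives (i).

An $A$-reflection $s$ fixes $\chi_R$ if, and only if, $\langle\chi_R,b_s\rangle=0$ in $\Z/2\Z$. By (i), this holds for $s\in W_R$. A reflection subgroup of type ${\bf F}_4$ of $W_A$ is a whole factor of $W_A$. If it contains exactly ten reflections of $W_R$, choose in it a reflection $s$ whose product with the reflection in $\beta$ has order $3$. Then $\langle\beta,b_s\rangle=\pm1$, so $s$ does not fix $\chi_R$. This proves (ii).

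Finally, $W_R$ acts on $U$ as the product of the symmetric groups of the blocks. The group $\oQ_R$ acts by all sign changes on the blocks contained in $I_R$, and by the even sign changes on each other block. Hence (iii).
\end{proof}

\section{Proof of Theorem \ref{thmC}}

\subsection{The structure of $\Delta$}
Let $W$ be the image of $\Delta$ in $A$, and set $C=\Delta\cap\oY$. The relation $\Delta\approx\wW_{R_0}$ gives $|\Delta|=|\wW_{R_0}|$, and shows that each class function on $A$ has the same mean on $W$ as on $W_{R_0}$. By Lemma \ref{lemdeg} (i), $W$ is a reflection group and $\Delta$ acts on $U$ as a reflection group. The reflections of $W$ are $A$-reflections, and $W$ has as many split ones, and as many nonsplit ones, as $W_{R_0}$. Its fixed space has the same dimension as that of $W_{R_0}$, so $W$ has maximal rank in $W_A$. We set $N={\rm N}(W)$.

For an $A$-reflection $s$, let $\Sigma_s=\{(y,s):y\in(1-s)\oY\}$. This set has one element if $s$ is split, and two otherwise. The union $\Sigma$ of the $\Sigma_s$ is stable under conjugation in $\wA$, and $\wW_{R_0}$ contains $\Sigma_s$ for each reflection $s$ of $W_{R_0}$. Therefore
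$$|\Delta\cap\Sigma|=|\wW_{R_0}\cap\Sigma|=\sum_{s\in W_{R_0}}|\Sigma_s|=\sum_{s\in W}|\Sigma_s|,$$
where $s$ runs over reflections. It follows that $\Delta$ contains $\Sigma_s$ for each reflection $s$ of $W$. In other words,
\begin{equation}\label{eqsemi}
\Delta=C\rtimes W,\qquad\text{and}\qquad (1-s)\oY\subset C\ \text{ for each reflection } s\in W.
\end{equation}
Set $I=\{i:e_i^\vee\in C\}$. The $e_i^\vee$ form a conjugation-stable subset of $\wA$, so $|I|=|I_{R_0}|$ by Lemma \ref{lemchi} (i).

\begin{prop}\label{propvector}
Let $R',\sigma,d$ be as in Theorem \ref{thmC}. Then some $A$-conjugate $R''$ of $R'$ satisfies $W_{R''}=W$ and $I\subset I_{R''}$.
\end{prop}

\begin{proof}
By Lemma \ref{lemdeg} (ii) we have ${\rm N}(W_{R'})=N$. Let $\wA$ act on $V$ through $A$, and let
$$M\ \subset\ \Sym^N V\otimes\Q[X/2X]$$
be the subrepresentation generated by $J_{W_{R'}}\otimes[\chi_{R'}]$. We have $M=\bigoplus_\psi M_\psi\otimes[\psi]$, where $M_\psi$ is spanned by the $J_{W_{R''}}$ for the conjugates $R''$ of $R'$ with $\chi_{R''}=\psi$.

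Let us compute the invariants of $\Delta$ in $M\otimes\det V$. Invariance under $C$ retains the $\psi$ which vanish on $C$. By \eqref{eqsemi} these $\psi$ are fixed by $W$, so the component in $M_\psi$ has to be anti-invariant under $W$. As it has degree $N$, it is a multiple of $J_W$. The invariants therefore have the basis
\begin{equation}\label{eqbasis}
\{\,J_W\otimes[\psi]\ :\ \psi(C)=0,\ J_W\in M_\psi\,\}.
\end{equation}
The same computation applies to $\wW_{R'}$, with $(\oQ_{R'},W_{R'})$ in place of $(C,W)$. In this case $\sigma$ acts on the basis as a permutation multiplied by a single sign, and the permutation fixes the element indexed by $\chi_{R'}$. So $\sigma$ has nonzero trace on the invariants of $\wW_{R'}$.

This trace is the mean of the character of $M\otimes\det V$ on $\wW_{R'}\sigma$. By hypothesis it is also the mean on $\Delta d$, that is, the trace of $d$ on the invariants of $\Delta$. Hence $\Delta$ has a nonzero invariant vector. By \eqref{eqbasis} there is a $\psi$ with $\psi(C)=0$ and $J_W\in M_\psi$.

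Let $W_1$ be generated by the $A$-reflections fixing $\psi$. It contains $W$, as well as each $W_{R''}$ with $\chi_{R''}=\psi$, and $M_\psi$ is the sum of the corresponding $W_1$-modules $j(W_{R''})$. By complete reducibility, one of them contains a nonzero anti-invariant of $W$, hence contains $J_W$. Lemmas \ref{lemmac} and \ref{lemchi} (ii) show that $W_{R''}$ is conjugate to $W$ in $W_1$. After conjugating, we have $W_{R''}=W$ and still $\chi_{R''}=\psi$. As $\psi$ vanishes on $C$, Lemma \ref{lemchi} (i) gives $I\subset I_{R''}$.
\end{proof}

\subsection{End of the proof}
Apply the proposition to $R'=R_0$ and $\sigma=d=1$. As $|I|=|I_{R_0}|$, we obtain a conjugate $R$ of $R_0$ with $W_R=W$ and $I_R=I$. The normalizer of $\Delta$ preserves $W$ and $I$, hence $R$.

For a general $R'$, we may assume $W_{R'}=W_R$ and $I_R\subset I_{R'}$ by the proposition. By Lemma \ref{lemdeg} (ii), the images of $\wW_{R'}$, $\Delta$ and $\wW_R$ in $\GL(U)$ have the same number of reflections. Since $R$ and $R'$ have the same blocks, Lemma \ref{lemchi} (iii) gives $|I_{R'}|=|I_R|$. Thus $R'=R$. \qed

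\begin{remark}\label{remF4}
The analogous statement for the groups $W_R\subset A$ is false. Let $\pi_1,\dots,\pi_4$ be the permutation characters of $W({\bf F}_4)$ on the twelve short root lines, on their three orthogonal frames, on the twelve long root lines, and on their three orthogonal frames. The stabilizers are four nonconjugate reflection subgroups of rank $4$. Both $\pi_1-\pi_2$ and $\pi_3-\pi_4$ are the character of the space of traceless quadratic forms, so $\det(\pi_p(g_q))=0$ for all $g_1,\dots,g_4$. Let $A$ be the wreath product of $W({\bf F}_4)$ by the alternating group $\mathfrak A_4$. The products of the four stabilizers, taken in two orders which differ by a transposition, then have the same permutation character in $A$. They are not conjugate. This use of an alternating group goes back to Larsen and Pink \cite{LP90}.
\end{remark}

\section{Frobenius classes in finite reductive groups}\label{secfinite}

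\subsection{Generic polynomials}\label{pargeneric}
Let $T$ be a subtorus of $\mathbb G_{\rm m}^m$ over $\Z$, with character group $X$. The $m$ coordinates are called the {\it weights}. Let $A$ be the group of automorphisms of $X$ preserving the multiset of weights. It is induced by the permutations of the coordinates which normalize $T$. In characteristic $\neq 2$ we identify $\oY$ with $T[2]$, and $\wA$ acts on $T$ by $(y,a)\cdot s=y\,a(s)$.

Choose a finite $A$-stable set $\Xi\subset X-\{0\}$ containing:
\begin{itemize}
\item[--] for each $a\neq 1$ in $A$, a character of the form $a\xi-\xi$,
\item[--] for each permutation $\pi$ not normalizing $T$, the restriction to $T$ of a character of $\mathbb G_{\rm m}^m$ which is trivial on $\pi(T)$.
\end{itemize}
Set $\delta=\prod_{\xi\in\Xi}(1-\xi)$, an $A$-invariant function on $T$. A point $t$ of $T$ is {\it generic} if $\delta(t)\neq 0$, and its characteristic polynomial is then also called generic. Such a $t$ has trivial stabilizer in $A$, and the points of $T$ with the same characteristic polynomial form its $A$-orbit.

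Let $\mathsf k$ be a perfect field of characteristic $\neq 2$ and let $P\in\mathsf k[t]$ be generic. The set
$$\Omega(P)=\{s\in T(\overline{\mathsf k}) : s^2 \text{ has characteristic polynomial } P\}$$
is a torsor under $\wA$, and the action of $\wA$ commutes with that of $\Gal_{\mathsf k}$. Choosing $s\in\Omega(P)$, we get a homomorphism $\varphi:\Gal_{\mathsf k}\to\wA$ defined by $\gamma(s)=\varphi(\gamma)^{-1}s$. For $\mathsf k=\F_\ell$, we denote by $\Fr(P)$ the conjugacy class of the image of the Frobenius automorphism.

\subsection{A count of maximal tori}\label{partori}
Let $\ell$ be odd and let $\mathbf G$ be a connected reductive group over $\F_\ell$, with a representation of dimension $m$. Assume that a maximal torus of $\mathbf G$, defined over $\F_\ell$, is identified with $T$ over $\overline\F_\ell$ in a way that matches the weights. The root datum $R$ of $\mathbf G$ then satisfies $W_R\subset A$. The Frobenius endomorphism of $\mathbf G$ acts on $T(\overline\F_\ell)$ by $t\mapsto\sigma(t^\ell)$, for some $\sigma\in A$ preserving $R$.

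Let $\mathbf G^{\rm sc}$ be the simply connected cover of the derived group, and $H$ the image of $\mathbf G^{\rm sc}(\F_\ell)$ in $\mathbf G(\F_\ell)$. If $f$ is a class function on $\wA$ and $h\in\mathbf G(\F_\ell)$ has characteristic polynomial $P$, set $f^\sharp(h)=f(\Fr(P))$ if $P$ is generic, and $f^\sharp(h)=0$ otherwise. The next lemma refines a count which is familiar for the Weyl group itself, see \cite{JKZ}.

\begin{lemma}\label{lemtori}
Assume that $gH$ is a square in the abelian group $\mathbf G(\F_\ell)/H$. Let $b$ be the proportion of elements of $gH$ whose characteristic polynomial is not generic. Then the mean of $f^\sharp$ on $gH$ differs from the mean of $f$ on $\wW_R\sigma$ by at most $b\,\max|f|$.
\end{lemma}

\begin{proof}
Up to conjugacy, the maximal tori of $\mathbf G$ over $\F_\ell$ are indexed by the $W_R$-conjugacy classes in $W_R\sigma$. A torus of type $u\in W_R\sigma$ has group of rational points
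$$T_u=\{t\in T(\overline\F_\ell): u(t^\ell)=t\},$$
and there are $|\mathbf G(\F_\ell)|/(|T_u|\,z_u)$ such tori, $z_u$ being the order of the centralizer of $u$ in $W_R$ \cite[\S3.3]{Car}. The map $T_u\to\mathbf G(\F_\ell)/H$ is surjective, and its kernel is the image of the analogous group $T_u^{\rm sc}$ \cite[Prop.~1.23]{DL}.

For $t\in T_u$, choose $s$ with $s^2=t$ and write $u(s^\ell)=y\,s$, with $y\in\oY$. The map $t\mapsto y$ is a homomorphism $T_u\to\oY/(1-u)\oY$, and the conjugacy class of $(y,u)$ in $\wA$ only depends on $t$. If $t$ is generic with polynomial $P$, this class is $\Fr(P)$, since $(y,u)\cdot s^\ell=s$. The homomorphism kills squares. By Lang's theorem applied in $\mathbf G^{\rm sc}$, it maps the image of $T_u^{\rm sc}$ onto the image of $\oQ_R$. So, as $t$ runs over $T_u\cap gH$, the element $y$ is uniformly distributed in the image of $\oQ_R$.

Consider now the pairs formed by a rational maximal torus and one of its points in $gH$. There are $|H|/z_u$ pairs of type $u$, hence $|H|$ pairs in all. By the previous paragraph, the mean of $f(y,u)$ over all pairs is the mean of $f$ on $\wW_R\sigma$. An element of $gH$ with generic polynomial is regular semisimple, because no reflection of $W_R$ fixes a generic point. It thus belongs to exactly one pair. The remaining pairs are $b\,|H|$ in number, and the lemma follows.
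\end{proof}

\section{Galois groups of Frobenius polynomials}\label{secgalois}

\subsection{Setting}\label{parsetting}
In this section $K$ is Galois over $\Q$, and $(r_\ell)$ is a compatible system of dimension $m$ and moderate height, with coefficients in $\Q$. We assume that its monodromy groups $G_\ell$ are connected.

By Serre \cite{Se81a}, there is a torus $T\subset\mathbb G_{\rm m}^m$ to which the maximal tori of $G_\ell$ are conjugate over $\overline\Q_\ell$, for every $\ell$. We use the notation of \S\ref{secfinite} for this torus. The root datum $R_\ell$ of $G_\ell$ is well defined up to $A$.

For $v\notin S$, let $t_v\in T(\overline\Q)$ have characteristic polynomial $P_v$. A nonzero $A$-invariant regular function on $T$ defines a nonzero class function on the connected group $G_\ell$. By the Cebotarev theorem for $\ell$-adic groups \cite{Se81b}, it vanishes at $t_v$ only for a set of $v$ of natural density $0$. In particular, $P_v$ is generic for a set of $v$ of density $1$. For those $v$, we denote by $\varphi_v:\Gal_\Q\to\wA$ the homomorphism of \S\ref{pargeneric}, defined by a square root of $t_v$.

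\begin{prop}\label{propmain}
Let $L_0$ be a number field and $\cV'$ a set of places of $K$ of natural density $1$. There exist
\begin{itemize}
\item[--] a set $\cL$ of primes of Dirichlet density $1$, and for each $\ell\in\cL$ an element $\sigma_\ell\in A$ preserving $R_\ell$,
\item[--] a finite Galois extension $L/\Q$ containing $L_0$, and an open subgroup $\Gamma_0\subset\Gal_\Q$ mapping onto $\Gal(L/\Q)$,
\item[--] a place $v\in\cV'$ with $P_v$ generic,
\end{itemize}
such that the group $\Delta=\varphi_v(\Gamma_0\cap\Gal_L)$ satisfies
$$\wW_{R_\ell}\,\sigma_\ell\ \approx\ \Delta\,\varphi_v(\gamma)$$
whenever $\ell\in\cL$ and $\gamma\in\Gamma_0$ restricts to a Frobenius element at $\ell$ on $L$.
\end{prop}

The rest of this section is devoted to the proof. Implied constants may depend on the system $(r_\ell)$.

\subsection{The analytic input}
We use (Z) only through the following form of the Cebotarev theorem. There are absolute constants $\theta<1$ and $c_0$ such that, for every Galois extension $M/M_0$ of number fields and every class function $F$ on $\Gal(M/M_0)$ with $|F|\leq 1$ and mean $\mu$, we have
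\begin{equation}\label{eqcheb}
\sum_{q_w\leq x}F(\Frob_w)=\mu\,{\rm Li}(x)+O\big(x^\theta(2+\log|d_M|)^{c_0}\big)\qquad(x\geq 2).
\end{equation}
Here $w$ runs over the places of $M_0$ unramified in $M$, $d_M$ is the discriminant, and the implied constant is absolute. Under the generalized Riemann hypothesis this is due to Lagarias and Odlyzko \cite{LO}. Their explicit formula gives it under (Z) as well, and \cite[Thm.~1.1]{FSW} contains a sharper statement. We shall combine it with the standard bound
$$\log|d_M|\ \ll\ [M:\Q]^2\,\Big(1+\sum_{p\,|\,d_M}\log p\Big),$$
for which see \cite[\S1]{Se81b}.

\begin{lemma}\label{lemlarsen}
There is a set $\cL_0$ of primes of Dirichlet density $1$ with the following property. For $\ell\in\cL_0$, the group $G_\ell$ extends to a reductive group $\mathcal G_\ell$ over $\Z_\ell$ such that $r_\ell(\Gal_K)\subset\mathcal G_\ell(\Z_\ell)$, and the image of the reduction $\bar r_\ell:\Gal_K\to\mathcal G_\ell(\F_\ell)$ contains the image $H_\ell$ of $\mathcal G_\ell^{\rm sc}(\F_\ell)$.
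\end{lemma}

\begin{proof}
Let $\Gamma_\ell^{\rm sc}\subset G_\ell^{\rm sc}(\Q_\ell)$ be the inverse image of the image of $\Gal_K$ in the adjoint group. Larsen's theorem \cite[Thm.~3.17]{La} asserts that $\Gamma_\ell^{\rm sc}$ is a hyperspecial maximal compact subgroup, for $\ell$ in a set of Dirichlet density $1$.

Fix $v$ with $P_v$ generic. For almost all $\ell$, the centralizer of $r_\ell(\Frob_v)$ in $G_\ell$ is a maximal torus which splits over the splitting field of $P_v$, and this field is unramified at $\ell$. So the vertex of the building fixed by $\Gamma_\ell^{\rm sc}$ is hyperspecial for $G_\ell$ and defines $\mathcal G_\ell$. The compact group $r_\ell(\Gal_K)$ normalizes $\Gamma_\ell^{\rm sc}$, hence fixes this vertex and lies in $\mathcal G_\ell(\Z_\ell)$. It contains the images of the commutators of $\Gamma_\ell^{\rm sc}$. We conclude because $\mathcal G_\ell^{\rm sc}(\F_\ell)$ is perfect for $\ell\geq5$.
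\end{proof}

For $\ell\in\cL_0$ the group scheme $\mathcal G_\ell$ preserves a lattice in $\Q_\ell^m$. Its special fibre is then as in \S\ref{partori}, with root datum $R_\ell$, and this defines $\sigma_\ell$. For the other primes, $\bar r_\ell$ denotes the reduction of $r_\ell$ with respect to any stable lattice.

\subsection{A quadratic residue condition}
In order to apply Lemma \ref{lemtori}, we need $\bar r_\ell(\Frob_v)$ to be a square modulo $H_\ell$. Choose an ideal $\mm$ of $\mathcal O_K$ such that
\begin{itemize}
\item[--] every element $\equiv 1\bmod\mm$ is a square in $K_w$ for all $w\in S$,
\item[--] every unit $\equiv1\bmod\mm$ is a square in $K$.
\end{itemize}
The second condition can be met because $\mathcal O_K^\times$ is finitely generated, and a nonsquare remains a nonsquare modulo infinitely many primes. We also take $\mm$ divisible by the places in $S$.

Let $K_\mm$ be the narrow ray class field modulo $\mm$, and let $\Gamma=\Gal_{K_\mm}$, with its Haar probability measure. Let $\cV$ be the set of places prime to $\mm$ which split completely in $K_\mm$. Each $v\in\cV$ has a totally positive generator $\pi_v\equiv1\bmod\mm$, unique up to squares. From now on we discard the primes $\ell$ dividing $6\,d_K\,[K_\mm:K]$ or the norm of $\mm$.

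Class field theory provides a homomorphism $\kappa_\ell$ from $\Gamma$ to the group of square classes of $(\mathcal O_K/\ell)^\times$, such that $\kappa_\ell(\Frob_v)$ is the class of $\pi_v$. The maps $\kappa_\ell$ and $\kappa_\ell\times\kappa_{\ell'}$, for $\ell\neq\ell'$, are surjective. Let $a_\ell(g)$ be the number of square roots in $\mathcal O_K/\ell$ of a representative of $\kappa_\ell(g)$. Then
\begin{equation}\label{eqa}
0\leq a_\ell\leq2^{[K:\Q]},\qquad\int_\Gamma a_\ell=1,\qquad\int_\Gamma a_\ell\,a_{\ell'}=1\quad(\ell\neq\ell').
\end{equation}
If $\ell\in\cL_0$ and $a_\ell(g)\neq0$, then $\bar r_\ell(g)$ is a square in $\mathcal G_\ell(\F_\ell)/H_\ell$. Indeed, we may assume $g=\Frob_v$ with $v\in\cV$ prime to $\ell$. Then $\pi_v$ is a local square at the places in $S$, above $\ell$, and at infinity. By Artin reciprocity, every quadratic character of $\Gal_K$ unramified outside these places is trivial on $\Frob_v$.

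\subsection{Averaging over $v$}
Let $f$ be an irreducible character of $\wA$. For $g\in\Gamma$, let $P$ be the characteristic polynomial of $\bar r_\ell(g)$, and set
$$F_\ell(g)=a_\ell(g)\,f(\Fr(P))\ \text{ if $P$ is generic},\qquad F_\ell(g)=0\ \text{ otherwise}.$$
Let $m_\ell=\int_\Gamma F_\ell$, and let $b_\ell$ be the measure of the set of $g\in\Gamma$ for which $P$ is not generic. For $\ell\in\cL_0$, let $\mu_\ell$ be the mean of $f$ on $\wW_{R_\ell}\sigma_\ell$. The $\mu_\ell$ lie in a finite set $\mathcal Z$, since $\wA$ has finitely many subsets.

Let $K_\ell$ be the compositum of the field cut out by $\bar r_\ell$ and of the narrow ray class field modulo $\mm\ell$. The function $F_\ell$ factors through $\Gal(K_\ell/K)$. The degree of $K_\ell$ and the logarithm of its discriminant are $\ell^{O(1)}$.

\begin{lemma}\label{lemlocal}
For $\ell\in\cL_0$ we have $m_\ell=\mu_\ell+O(b_\ell)$. If moreover $\ell'\in\cL_0-\{\ell\}$, $\ell\nmid[K_{\ell'}:K]$ and $\ell'\nmid[K_\ell:K]$, then
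$$\int_\Gamma F_\ell\,\overline{F_{\ell'}}=\mu_\ell\,\overline{\mu_{\ell'}}+O(b_\ell+b_{\ell'}).$$
\end{lemma}

\begin{proof}
Work in $\Gal(K_\ell/K)$ for the first assertion, and in $\Gal(K_\ell K_{\ell'}/K)$ for the second. Let $N_\ell$ be the subgroup generated by the elements of $\ell$-power order. It lies in the image of $\Gamma$ and in the kernel of $\kappa_\ell$. We have $\bar r_\ell(N_\ell)=H_\ell$ by Lemma \ref{lemlarsen}, because $H_\ell$ is generated by unipotent elements and has index prime to $\ell$ in $\mathcal G_\ell(\F_\ell)$. By Lemma \ref{lemtori}, averaging $F_\ell$ over the cosets of $N_\ell$ gives $\mu_\ell\,a_\ell$, up to a function of ${\rm L}^1$-norm $O(b_\ell)$. With \eqref{eqa}, this proves the first assertion.

In the second case $N_\ell$ acts trivially on $K_{\ell'}$, and $N_{\ell'}$ acts trivially on $K_\ell$. We may thus replace $F_\ell$ by $\mu_\ell a_\ell$ in the integral, and then $F_{\ell'}$ by $\mu_{\ell'}a_{\ell'}$. We conclude again by \eqref{eqa}.
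\end{proof}

\subsection{Averaging over $\ell$}
For $v\in\cV$, let $\Lambda_v$ be the $\Gal_\Q$-set of square roots of $\pi_v$ in $K\otimes\overline\Q$. If $P_v$ is generic, let $f_v$ be the product of $f\circ\varphi_v$ and of the permutation character of $\Lambda_v$. This is a character of $\Gal_\Q$ of bounded degree. If $P_v$ is not generic, set $f_v=0$. We also set
$$f_v(\ell)=F_\ell(\Frob_v)\ \text{ if } v\nmid\ell,\qquad f_v(\ell)=0\ \text{ if } v\,|\,\ell.$$

If $P_v$ is not generic, then $f_v(\ell)=0$ for all $\ell$. Assume that it is generic. The number $\delta(t_v)$ is then a nonzero rational number, of height $O(\log q_v)$ by the moderate height assumption. Let $\ell$ be prime to $q_v$ and to the numerator of $\delta(t_v)$. Then $P_v\bmod\ell$ is generic, and reduction at a place above $\ell$ maps $\Omega(P_v)$ bijectively onto $\Omega(P_v\bmod\ell)$. So $\varphi_v$ and $\Lambda_v$ are unramified at $\ell$, and
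$$f_v(\ell)=f_v(\Frob_\ell).$$
This identity thus holds for all but $O(\log q_v)$ primes $\ell$. Moreover $f_v$ factors through a number field of bounded degree, whose discriminant has logarithm $O(\log q_v)$.

Let $\EE_{v\leq x}$ denote the mean over the $v\in\cV$ with $q_v\leq x$, and $\EE_{\ell\leq z}$ the mean over the primes $\ell\leq z$. Let $\langle\ ,\ \rangle$ and $\|\ \|$ refer to ${\rm L}^2(\Gal_\Q)$. For a locally constant class function $h$ on $\Gal_\Q$ we write $h(\ell)=h(\Frob_\ell)$, ignoring finitely many primes.

Put $z=x^\eta$ with $\eta>0$ small enough. By \eqref{eqcheb}, there is $c>0$ such that the following estimates hold for $q_v,q_{v'}\leq2x$, for $\ell,\ell'\leq z$, for $x\leq x'\leq2x$, and for any fixed $h$ as above:
\begin{align}
\EE_{\ell\leq z}\,f_v(\ell)\overline{f_{v'}(\ell)}&=\langle f_v,f_{v'}\rangle+O(x^{-c}),\label{eq1}\\
\EE_{\ell\leq z}\,f_v(\ell)\overline{h(\ell)}&=\langle f_v,h\rangle+O_h(x^{-c}),\label{eq2}\\
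\EE_{v\leq x'}\,f_v(\ell)&=m_\ell+O(x^{-c}),\label{eq3}\\
\EE_{v\leq x}\,f_v(\ell)\overline{f_v(\ell')}&=\int_\Gamma F_\ell\,\overline{F_{\ell'}}+O(x^{-c}).\label{eq4}
\end{align}
Indeed, the error term is $z^{\theta-1}(\log x)^{O(1)}$ in the first two lines, and $x^{\theta-1}z^{O(1)}\log x$ in the last two.

In the same way, $b_\ell$ is, up to $O(x^{-c})$, the proportion of $v\in\cV$ with $q_v\leq x$ such that $P_v\bmod\ell$ is not generic. The $v$ with $P_v$ not generic have density $0$, and each other $v$ is counted for $O(\log x)$ primes $\ell$. Hence
\begin{equation}\label{eqb}
\EE_{\ell\leq z}\,b_\ell\longrightarrow0\qquad(z\to\infty).
\end{equation}

\subsection{Proof of Proposition \ref{propmain}}
As $\cL_0$ has Dirichlet density $1$, there is a sequence $z_j\to\infty$ along which the proportion of primes $\ell\leq z_j$ lying in $\cL_0$ tends to $1$. We set $x_j=z_j^{1/\eta}$.

\medskip
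{\it Step 1: the means of the $f_v$ converge to a continuous function.} Set $f^x=\EE_{v\leq x}f_v$ and $f^x(\ell)=\EE_{v\leq x}f_v(\ell)$. For $x\leq x'\leq2x$, estimates \eqref{eq1} and \eqref{eq3} give
$$\|f^x-f^{x'}\|^2=\EE_{\ell\leq z}\,|f^x(\ell)-f^{x'}(\ell)|^2+O(x^{-c})=O(x^{-c}).$$
Summing over dyadic intervals, we see that $f^x$ converges in ${\rm L}^2$ to a class function $f^\infty$. Each $f^x$ is a combination $\sum c_\chi\chi$ of irreducible characters of $\Gal_\Q$, with $c_\chi\geq0$ and $\sum c_\chi\chi(1)$ bounded independently of $x$. These properties pass to the limit. The series of $f^\infty$ thus converges uniformly, and $f^\infty$ is continuous. For $h$ locally constant, \eqref{eq1}, \eqref{eq2} and \eqref{eq3} also show
\begin{equation}\label{eqlimit}
\lim_{z\to\infty}\EE_{\ell\leq z}\,|m_\ell-h(\ell)|^2=\|f^\infty-h\|^2.
\end{equation}

\medskip
{\it Step 2: the number $\mu_\ell$ is determined by a Frobenius class.} By Lemma \ref{lemlocal} and \eqref{eqb}, the distance from $m_\ell$ to $\mathcal Z$ tends to $0$ in mean along the $z_j$. So \eqref{eqlimit} implies $\|{\rm dist}(h,\mathcal Z)\|\leq\|f^\infty-h\|$. Letting $h$ tend uniformly to $f^\infty$, we find that $f^\infty$ takes its values in $\mathcal Z$. Being continuous, it is locally constant.

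Choose a finite Galois extension $L/\Q$ containing $K$ and $L_0$, such that $f^\infty$ factors through $\Gal(L/\Q)$ for each of the finitely many characters $f$. Take $h=f^\infty$ in \eqref{eqlimit}, and use again Lemma \ref{lemlocal}, \eqref{eqb} and the finiteness of $\mathcal Z$. We obtain
\begin{equation}\label{eqfrob}
\mu_\ell=f^\infty(\ell)\qquad\text{for every } f \text{ and every } \ell\in\cL,
\end{equation}
where $\cL$ is the complement in $\cL_0$ of a set of natural density $0$. We remove from $\cL$ the primes ramified in $L$.

\medskip
{\it Step 3: a single place reproduces the mean.} Let $h$ be an irreducible character of $\Gal(L/\Q)$, and take $x=x_j$, $z=z_j$. By \eqref{eq2}, \eqref{eq3} and \eqref{eq4}, the mean $\EE_{v\leq x}\,|\langle f_v-f^\infty,h\rangle|^2$ is equal, up to $o(1)$, to
$$\EE_{\ell\leq z}\,\EE_{\ell'\leq z}\ \overline{h(\ell)}\,h(\ell')\int_\Gamma\big(F_\ell-f^\infty(\ell)\big)\,\overline{\big(F_{\ell'}-f^\infty(\ell')\big)}.$$
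The integer $[K_\ell:K]$ has $O(\log z)$ prime factors. So all pairs $(\ell,\ell')$, except a proportion $o(1)$, lie in $\cL\times\cL$ and satisfy the assumptions of Lemma \ref{lemlocal}. For these pairs the integral is $O(b_\ell+b_{\ell'})$, by \eqref{eqfrob}. By \eqref{eqb} the whole expression tends to $0$.

Now $\langle f_v,h\rangle$ is an integer, and $\langle f^\infty,h\rangle$ does not depend on $v$. They must therefore be equal for a proportion $1-o(1)$ of the $v\in\cV$ with $q_v\leq x_j$. We can thus find $v\in\cV\cap\cV'$, with $P_v$ generic and $q_v$ a prime number unramified in $L$, such that they are equal for all $f$ and $h$. For this $v$, the mean of $f_v$ on each coset $\gamma\,\Gal_L$ is $f^\infty(\gamma)$.

\medskip
{\it Step 4: removing the quadratic condition.} As $K$ is Galois, the prime $q_v$ splits completely in $K$. The conjugates of $\pi_v$ generate the distinct primes above it, and these are unramified in $L$. So the conjugates of $\pi_v$ are independent in $L^\times$ modulo squares, and $\Gal_L$ acts transitively on $\Lambda_v$. Let $\Gamma_0\subset\Gal_\Q$ be the stabilizer of a point of $\Lambda_v$. It maps onto $\Gal(L/\Q)$.

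Let $\gamma\in\Gamma_0$. Write the permutation character of $\Lambda_v$ as the sum of the indicator functions of the stabilizers of its points. These stabilizers are conjugate under $\Gal_L$, and each contains a proportion $1/|\Lambda_v|$ of $\gamma\,\Gal_L$. The mean of $f_v$ on $\gamma\,\Gal_L$ is thus the mean of $f\circ\varphi_v$ on $\gamma\,(\Gamma_0\cap\Gal_L)$, that is, the mean of $f$ on $\Delta\varphi_v(\gamma)$. By Step 3 and \eqref{eqfrob}, it is $\mu_\ell$ when $\ell\in\cL$ and $\gamma$ restricts to a Frobenius element at $\ell$. As this holds for every irreducible character $f$, the proposition is proved. \qed

\section{Proof of Theorems \ref{thmA} \& \ref{thmB}}

Theorem \ref{thmA} follows from Theorem \ref{thmB} and Deligne's theorem \cite{Del}. Indeed, the semisimplifications of the ${\rm H}^i(\mathcal X_{\overline K},\Q_\ell)$ form a compatible system, and the roots of $P_v$ are algebraic integers whose complex absolute values are all $q_v^{i/2}$. We now prove Theorem \ref{thmB}.

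\subsection{An auxiliary system}
Set $e=[E:\Q]$. For $1\leq j\leq e$, let $r^{(j)}_\ell$ be the representation $\bigoplus_{\lambda|\ell}\rho_\lambda^{\otimes j}$, viewed over $\Q_\ell$. These are compatible systems of moderate height with coefficients in $\Q$. In this section, $G_\ell$ denotes the monodromy group of $r^{(1)}_\ell$. Each $r_\ell^{(j)}$ is an algebraic representation of $G_\ell$.

Replacing $K$ by a finite extension affects neither the identity components nor the height condition. By \cite{Se81a}, we may thus assume that $K$ is Galois over $\Q$ and that all the $G_\ell$ are connected.

By B\"ockle and Hui \cite[Thm.~1.1 (ii)]{BH}, there are faithful representations of the abelianizations of the $G_\ell$ which form a compatible system $(r_\ell^{(0)})$ with coefficients in $\Q$. Its Frobenius eigenvalues are monomials of bounded degree in those of $r^{(1)}_\ell$, so it has moderate height. Choose an integer $B$ larger than all the $\dim r_\ell^{(j)}$, and set
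$$r_\ell=\bigoplus_{j=0}^e\big(r_\ell^{(j)}\big)^{\oplus B^j}.$$
This system has monodromy groups $G_\ell$ and is as in \S\ref{parsetting}, whose notation we adopt. Writing the multiplicities of the weights in base $B$, we recover the formal character of each $r_\ell^{(j)}$ from that of $r_\ell$. These formal characters are therefore elements of $\Z[X]$ which are fixed by $A$ and independent of $\ell$. This has two consequences.

First, the weights of $r_\ell^{(0)}$ span an $A$-stable subspace of $V$, which is the fixed space of $W_{R_\ell}$ for every $\ell$. If $V_1$ is its orthogonal complement, all the $R_\ell$ are admissible.

Second, over $\overline\Q_\ell$ the representation $r_\ell^{(1)}$ is the sum of representations $\rho_\tau$ indexed by the embeddings $\tau:E\to\overline\Q_\ell$. Let $c_\tau\in\Z[X]$ be their formal characters. The power sums $\sum_\tau c_\tau^j$, for $1\leq j\leq e$, are the formal characters of the $r_\ell^{(j)}$. As $\Z[X]$ is a domain, they determine the multiset of the $c_\tau$. So the set $\mathcal C=\{c_\tau\}$ is stable under $A$ and independent of $\ell$. If $\tau$ induces $\lambda$, then $G_\lambda^\circ$ becomes over $\overline\Q_\ell$ the image of $G_\ell$ under $\rho_\tau$. Its complex type thus only depends on the $A$-conjugacy class of the pair $(R_\ell,c_\tau)$.

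\subsection{End of the proof}
Let $\cV'$ be the set of $v\notin S$ such that the numbers $c(t_v)$, for $c\in\mathcal C$, are distinct. It has natural density $1$ by \S\ref{parsetting}. Apply Proposition \ref{propmain} with this set and with $L_0=E$.

Choose $\ell_0\in\cL$ split in $L$. Then $\wW_{R_{\ell_0}}\sigma_{\ell_0}\approx\Delta$. This coset must contain the identity, so it equals $\wW_{R_{\ell_0}}$, and Theorem \ref{thmC} applies to $\Delta$. The group $D=\varphi_v(\Gamma_0)$ normalizes $\Delta$. We obtain a root datum $R$, stable under $D$, to which $R_\ell$ is conjugate for every $\ell\in\cL$.

It remains to see that the pairs $(R,c)$, for $c\in\mathcal C$, are all conjugate. It is enough to show that $D$ acts transitively on $\mathcal C$. Let $u\in E$ be the trace of $\rho_\lambda(\Frob_v)$. The numbers $c(t_v)$, for $c\in\mathcal C$, are the conjugates of $u$. They are permuted transitively by $\Gamma_0$, since $\Gamma_0$ maps onto $\Gal(L/\Q)$ and $L\supset E$. On the other hand, if $a\in A$ is the image of $\varphi_v(\gamma)$, we have
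$$\gamma\big(c(t_v)\big)=c(a^{-1}t_v)=(ac)(t_v).$$
As $v\in\cV'$, the map $c\mapsto c(t_v)$ is injective on $\mathcal C$, and transitivity follows.

We may therefore take for $G$ the image of the complex reductive group with root datum $R$ in its representation of character $c$, for any $c\in\mathcal C$. \qed

\end{document}
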